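\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\def\R{\mathbb{R}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}

\title{Reeb flows as Beltrami fields of a prescribed Riemannian metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
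\maketitle

\begin{abstract}
Every Reeb flow on a $3$-manifold is, up to a time change, a rotational Beltrami field for some Riemannian metric. We prove that on a closed manifold the metric can be prescribed. Given any metric $g$ and any positive contact form $\alpha$, there is a diffeomorphism $\Phi$ isotopic to the identity such that $\star_gd(\Phi^*\alpha)=f\,\Phi^*\alpha$ with $f>0$. Thus every Reeb flow is a curl eigenfield in every conformal class, and every contact structure is isotopic to one which is weakly compatible with a given metric, for instance a hyperbolic one. We also show that in every conformal class, every positive contact structure is defined up to isotopy by the first curl eigenform of some metric. Near-contact forms are realized as well, after a modification in an arbitrarily small neighborhood of their zeros.
\end{abstract}

\tableofcontents

\section{Introduction}

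\paragraph{Context.} A $1$-form $\alpha$ on an oriented Riemannian $3$-manifold $(M,g)$ is a (positive) \emph{rotational Beltrami form} if
\begin{equation}\label{eq:beltrami}
\star_gd\alpha=f\alpha
\end{equation}
for a smooth function $f>0$. Equivalently, $\alpha$ is a curl eigenform with eigenvalue $1$ for the conformal metric $f^2g$. A solution without zeros is a contact form. Conversely, every positive contact form solves \eqref{eq:beltrami} for \emph{some} metric \cite{CH,EG}. This is the correspondence of Etnyre and Ghrist, which turns Reeb flows into stationary solutions of the Euler equations. Cardona and Kepplinger \cite{CK} recently extended it to forms with transverse zeros.

In these results the metric is built from the form, and one has no say in what it is. The opposite problem, raised in the introduction of \cite{CK}, is to start from a metric and to obtain contact structures by solving \eqref{eq:beltrami}. In the language of Etnyre, Komendarczyk and Massot \cite{EKM}, one asks for contact structures which are \emph{weakly compatible} with a given metric. That notion was introduced in part to accommodate closed hyperbolic manifolds, where no solution with $f$ and $|\alpha|$ both constant exists. Spectral theory always provides solutions of \eqref{eq:beltrami}, but it says nothing about their zeros. Solutions without zeros have been found for special metrics, such as the round sphere and the flat torus \cite{PS}. To our knowledge, it was not known whether an arbitrary metric admits even one.

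\paragraph{Prescribing the metric.} Our main result is that every metric admits all of them.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed oriented Riemannian $3$-manifold and let $\alpha$ be a positive contact form on $M$. Then there are a diffeomorphism $\Phi$ of $M$, isotopic and arbitrarily $C^0$-close to the identity, and a smooth function $f>0$ such that
$$\star_g\,d(\Phi^*\alpha)=f\,\Phi^*\alpha .$$
Moreover, if $g_0$ is any metric with $\star_{g_0}d\alpha=\alpha$, then any finite number of nonzero curl eigenvalues of $f^2g$ can be made arbitrarily close to the corresponding eigenvalues of $g_0$.
\end{theorem}

It is the contact \emph{form} that is realized, so the Reeb dynamics is reproduced exactly. We single out two consequences.
\begin{enumerate}
\item \emph{Weak compatibility is unobstructed.} Every positive cooriented contact structure is isotopic to one which is weakly compatible with $g$. On a closed hyperbolic manifold, this applies to the hyperbolic metric and to tight and overtwisted structures alike.
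\item \emph{Every conformal class carries all of Reeb dynamics.} Every Reeb flow on $M$ is smoothly orbit equivalent to a curl eigenfield, hence to a stationary Euler flow, of a metric conformal to $g$. For example, the contact Anosov flows on hyperbolic manifolds of \cite{FH} occur for conformally hyperbolic metrics. The Turing complete Reeb flows on $S^3$ of \cite{CMPP} occur for conformally round metrics.
\end{enumerate}

The control on the spectrum allows us to place any contact structure at its bottom.

\begin{theorem}\label{thm:first}
Let $(M,g)$ be a closed connected oriented Riemannian $3$-manifold, let $\xi$ be a positive cooriented contact structure, and let $\Lambda>1$. There is a metric conformal to $g$ whose only nonzero curl eigenvalue in $[-\Lambda,\Lambda]$ is $1$. This eigenvalue is simple, and its eigenform is a contact form with kernel isotopic to $\xi$.
\end{theorem}

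The dual vector field is then, up to sign, the unique minimizer of the energy among exact divergence-free fields with the same helicity; see \cite{AK} for this variational problem. Ghrist and Komendarczyk \cite{GK} found the first overtwisted minimizers, for specially constructed metrics. By Theorem \ref{thm:first}, minimality puts no restriction on the contact structure, even when the conformal class is fixed. A counterpart for nodal sets of the first Laplace eigenfunction is in \cite{EPS}.

\paragraph{Forms with zeros.} A transversely vanishing $1$-form $\alpha$ is a positive \emph{near-contact form} \cite{SS,CK} if $\alpha\wedge d\alpha=F\operatorname{vol}$, where $F\geq0$ vanishes exactly at the zeros of $\alpha$ and has nondegenerate minima there. Its kernel is a \emph{near-contact structure}. We call two such structures \emph{equivalent} if they are related by a homeomorphism which is a diffeomorphism away from the zeros. It is shown in \cite{CK} that every near-contact structure is defined by a curl eigenform of some metric. Here too the conformal class can be prescribed.

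\begin{theorem}\label{thm:near}
Let $(M,g)$ be a closed oriented Riemannian $3$-manifold, let $\alpha$ be a positive near-contact form, and let $O$ be a neighborhood of its zeros. There are a near-contact form $\tilde\alpha$ and a diffeomorphism $\Phi$ isotopic to the identity such that $\tilde\alpha=\alpha$ outside $O$, $\ker\tilde\alpha$ is equivalent to $\ker\alpha$, and $\Phi^*\tilde\alpha$ is a rotational Beltrami form for $g$.
\end{theorem}

\begin{remark}
These results have the following limitations. The function $f$ cannot in general be constant, since a generic metric has only countably many curl eigenforms up to scale \cite{EP}. We obtain no bound on the derivatives of $f$ or of $|\Phi^*\alpha|_g$, so the theorems do not verify the hypotheses of the tightness criteria in \cite{EKM}. Finally, the modification in Theorem \ref{thm:near} is needed in general, because Beltrami forms satisfy a symmetry condition at their zeros \cite[Theorem 1.3]{CK}. We do not know whether it can be avoided when that condition holds.
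\end{remark}

\paragraph{The method.} The proof has an approximate part and an exact part.

The approximate part rests on the fact that rapidly oscillating conformal factors make $g$ behave like $g+a^2d\varphi^2$. This is the lamination formula of homogenization theory \cite{Milton}. The idea of approximating anisotropic media by isotropic ones goes back to Marino and Spagnolo \cite{MS}, and it is known that laminates, unlike general composites, have invertible correctors \cite{BMN}. We combine lamination with Nash's decomposition of a metric into terms $a^2d\varphi^2$ \cite{Nash}, and so pass from one conformal class to any other in finitely many steps. The layers are kept transverse to the Reeb field. As a result, each step changes the contact form by a diffeomorphism and a $C^\infty$-small error.

In the exact part, the error is pushed along the Reeb flow into finitely many balls and removed there by the Nash--Moser theorem. For this we prepare the balls in advance so that the linearized equation has a right inverse which is a differential operator. The use of such inverses for underdetermined equations is due to Gromov \cite[Section 2.3.8]{Gromov}.

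\paragraph{Structure of the paper.} Section \ref{sec:spectrum} collects the spectral facts we need. Section \ref{sec:corrugation} contains the approximate part and Section \ref{sec:free} the local theory for the exact part. Theorems \ref{thm:main} and \ref{thm:near} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:first} in Section \ref{sec:first}.

\section{Hodge operators and the curl spectrum}\label{sec:spectrum}

In this section we rewrite the curl eigenvalue problem in a form which is linear in the data, and record two perturbation lemmas.

\begin{convention}
All objects are smooth unless stated otherwise. The manifold $M$ is closed, oriented and, without loss of generality, connected. Contact and near-contact forms are positive. The negative case follows by reversing the orientation.
\end{convention}

A \emph{Hodge operator} is a bundle map $\mu:T^*M\to\Lambda^2T^*M$ for which $(\beta,\beta')\mapsto\beta\wedge\mu\beta'$ is symmetric and positive definite. In dimension three, each Hodge operator is the Hodge star of a unique metric, and $\star_{f^2g}=f\star_g$ on $1$-forms. We say that $\mu$ is \emph{conformal to $g$} if $\mu=f\star_g$ with $f>0$. The curl eigenvalue problem reads
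$$d\beta=\lambda\,\mu\beta .$$
For a fixed $\alpha$, the condition $d\alpha=\mu\alpha$ is pointwise convex in $\mu$, and it can be met wherever $\alpha\wedge d\alpha>0$. Solutions $\mu$ can therefore be patched by partitions of unity. A contact form satisfies \eqref{eq:beltrami} if and only if its Reeb field is $g$-orthogonal to its kernel \cite[Proposition 2.1]{EKM}.

On the Hilbert space of exact $L^2$ $2$-forms $\omega=d\beta$, consider the energy and the helicity,
$$\cE_\mu(\omega)=\int_M\mu^{-1}\omega\wedge\omega,\qquad \cH(\omega)=\int_M\beta\wedge d\beta .$$
The helicity does not depend on $\mu$, and it is continuous along weakly convergent sequences by Rellich's theorem. We list the nonzero eigenvalues with multiplicity as $\dots\le\lambda_{-1}<0<\lambda_1\le\lambda_2\le\cdots$. For $k>0$,
\begin{equation}\label{eq:minmax}
\frac1{\lambda_k(\mu)}=\max_{\dim V=k}\ \min_{0\neq\omega\in V}\frac{\cH(\omega)}{\cE_\mu(\omega)} .
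\end{equation}
The same formula with $-\cH$ gives $1/|\lambda_{-k}|$, so we only write out arguments for positive eigenvalues. By \eqref{eq:minmax}, if $C^{-1}\mu\le\mu'\le C\mu$, then corresponding eigenvalues differ by a factor of at most $C$.

\begin{lemma}\label{lem:ae}
If $C^{-1}\mu\le\mu_n\le C\mu$ and $\mu_n\to\mu$ almost everywhere, then $\lambda_k(\mu_n)\to\lambda_k(\mu)$ for every $k$.
\end{lemma}
\begin{proof}
We have $\cE_{\mu_n}(\omega)\to\cE_\mu(\omega)$ for each $\omega$, so $\limsup\lambda_k(\mu_n)\le\lambda_k(\mu)$. If $\omega_n\rightharpoonup\omega$, then $\cE_\mu(\omega)\le\liminf\cE_{\mu_n}(\omega_n)$. Take weak limits of $\cE_{\mu_n}$-orthonormal bases of maximizing subspaces in \eqref{eq:minmax}. The limits span a $k$-dimensional space, since $\cH$ remains positive definite on their coefficients. Using this space in \eqref{eq:minmax} gives $\lambda_k(\mu)\le\liminf\lambda_k(\mu_n)$.
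\end{proof}

\begin{lemma}\label{lem:simple}
Suppose that $d\alpha=\mu\alpha$, and let $B$ be a closed ball on which $\alpha\ne0$. There are Hodge operators $\mu'$ arbitrarily $C^\infty$-close to $\mu$, and equal to $\mu$ outside $B$, such that $d\alpha=\mu'\alpha$ and $1$ is a simple eigenvalue of $\mu'$.
\end{lemma}
\begin{proof}
Let $\nu:T^*M\to\Lambda^2T^*M$ be symmetric, positive semidefinite and supported in $B$, with kernel $\R\alpha$ on $\Int B$. Put $\mu_t=\mu+t\nu$. By analytic perturbation theory \cite[Chapter VII]{Kato}, the derivatives at $t=0$ of the eigenvalue branches through $1$ are the eigenvalues of the quadratic form $-\int\beta\wedge\nu\beta$ on the eigenspace.

Suppose this form vanishes on $\beta$. Then $\beta=u\alpha$ on $\Int B$, and the eigenvalue equation gives $du\wedge\alpha=0$. Since $\alpha$ is contact there, $u$ is constant. By unique continuation, $\beta$ is a multiple of $\alpha$ on all of $M$. Hence only the branch of $\alpha$ has zero derivative, and we take $\mu'=\mu_t$ with $t>0$ small.
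\end{proof}

\section{Conformal corrugations}\label{sec:corrugation}

The goal of this section is an approximate version of the main theorem. A \emph{simple pair} $(\alpha,\mu)$ consists of a transversely vanishing $1$-form, possibly without zeros, and a Hodge operator such that $d\alpha=\mu\alpha$ and the eigenvalue $1$ is simple.

\begin{prop}\label{prop:approx}
Let $(\alpha,\mu)$ be a simple pair, let $A\subset M$ be a compact set with $\alpha^{-1}(0)\subset\Int A$, and let $g$ be a metric such that $\mu$ is conformal to $g$ near $A$. Then there are simple pairs $(\alpha_n,\mu_n)$ with $\mu_n$ conformal to $g$, and diffeomorphisms $\Psi_n$ which are isotopic to the identity and equal to it on $A$, such that
\begin{equation}\label{eq:approx}
\Psi_n\xrightarrow{C^0}\id,\qquad \Psi_n^*\alpha_n\xrightarrow{C^\infty}\alpha,\qquad \lambda_k(\mu_n)\to\lambda_k(\mu)\ \text{ for all }k .
\end{equation}
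\end{prop}

\subsection{A single corrugation}

\begin{defi}
Let $(y_1,y_2,\varphi)$ be local coordinates and let $a$ be a function supported in their domain. We call $(a,\varphi)$ \emph{admissible} for $\alpha$ if this domain contains a compact flow box $Q$ of the Reeb field $R$ with the following properties. The box $Q$ is swept out by the orbits which start on a closed disk $D\subset\{\varphi=\varphi_0\}$ and end on $\{\varphi=\varphi_1\}$, we have $\alpha\neq0$ and $d\varphi(R)>0$ on $Q$, and $\supp a\subset\Int Q$.
\end{defi}

The next lemma is the basic step. Its proof is postponed to Section \ref{subsec:onestep}.

\begin{lemma}\label{lem:onestep}
Let $(\alpha,\mu)$ be a simple pair with $\mu$ conformal to $g+a^2d\varphi^2$, where $(a,\varphi)$ is admissible and $|a\,d\varphi|_g\le1$. Then there are simple pairs $(\alpha_n,\mu_n)$ with $\mu_n$ conformal to $g$, and diffeomorphisms $\Psi_n$ supported in $Q$ and isotopic to the identity, which satisfy \eqref{eq:approx}. Moreover, for a universal constant $C$ and uniformly on $M$,
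\begin{equation}\label{eq:angle}
|\alpha_n-\alpha|_g\le C\,|a\,d\varphi|_g\,|\alpha|_g+o(1).
\end{equation}
\end{lemma}

\subsection{Proof of Proposition \ref{prop:approx}}

Approximations as in \eqref{eq:approx} can be composed, by a diagonal argument. It therefore suffices to reach the conformal class of $g$ by finitely many applications of Lemma \ref{lem:onestep}, with flow boxes disjoint from $A$. The difficulty is to keep every step admissible, since each corrugation turns the Reeb field. We deal with this by grouping the steps into stages of a universal small size $\delta$.

Let $\nu_1,\dots,\nu_6$ be unit linear forms on $\R^3$ along the six axes of a regular icosahedron. Their squares form a basis of the space of quadratic forms, and the Euclidean metric equals $\frac12\sum\nu_l^2$. After a rotation and changes of sign, $\nu_l(\partial_3)\ge c$ for a universal $c>0$.

Choose a metric $h_0$ which equals $g$ near $A$ and to which $\mu$ is conformal. Subdivide the segment from $h_0$ to $g$ into metrics $h_0,h_1,\dots,h_N=g$ with $|h_{j+1}-h_j|_{h_j}\le\delta^2$. We describe the stage which starts with a simple pair, again denoted $(\alpha,\mu)$, with $\mu$ conformal to $h=h_j$ and $\alpha^{-1}(0)\subset\Int A$, and ends in the conformal class of $h'=h_{j+1}$.

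Let $\zeta:M\to[0,1]$ vanish near $A$ and equal $1$ on the support of $h-h'$. Then
$$(1+\delta\zeta^2)h-h'=\delta\zeta^2\,T,\qquad T=h+\delta^{-1}(h-h'),\qquad |T-h|_h\le\delta .$$
Each point of $\supp\zeta$ is the center of a closed coordinate ball, disjoint from $A$, on which $h$ is $\delta$-close to the Euclidean metric and $\alpha$ makes an angle less than $\delta$ with $dx_3$. On this ball $T=\sum_l c_l^2\,d\nu_l^2$, with smooth functions $c_l$ close to $1/\sqrt2$.

Cover $\supp\zeta$ by finitely many of the concentric balls whose radii are smaller by the factor $c/100$. Refine this cover to one of multiplicity at most four, and take subordinate functions $\chi_m$ with $\sum\chi_m^2=1$ on $\supp\zeta$. This gives a finite decomposition
\begin{equation}\label{eq:nash}
(1+\delta\zeta^2)h=h'+\sum_i a_i^2\,d\varphi_i^2 ,
\end{equation}
where each $a_i$ is of the form $\sqrt\delta\,\zeta\chi_mc_l$ and $\varphi_i=\nu_l$ in the corresponding chart. Every point lies in at most $24$ of the supports, and $|a_i\,d\varphi_i|\le C\sqrt\delta$.

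We remove the terms of \eqref{eq:nash} one at a time by Lemma \ref{lem:onestep}, taking $n$ large each time. By \eqref{eq:angle} and the bound on the overlaps, every form which occurs in this stage makes an angle at most $C\sqrt\delta$ with $dx_3$ on each of the coordinate balls, with $C$ universal. All intermediate metrics lie between $h'$ and $(1+\delta)h$, and each Reeb field is orthogonal to the kernel of its form for one of them. So the Reeb fields make an angle at most $C\sqrt\delta$ with $\partial_3$.

For a universal choice of $\delta$ we thus have $d\varphi_i(R)\ge\frac c2|R|$ on the whole coordinate ball, at every step. Let $r$ be the radius of the smaller ball containing $\supp a_i$. Consider the orbits which start on the central disk of radius $10r/c$ in $\{\varphi_i=-2r\}$ and end on $\{\varphi_i=2r\}$. They have length at most $8r/c$. Hence they stay in the chart and sweep out a flow box with the smaller ball in its interior. Every step is therefore admissible. The zeros remain in $\Int A$ by \eqref{eq:approx}, and after $N$ stages the proposition follows. \qed

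\subsection{Proof of Lemma \ref{lem:onestep}}\label{subsec:onestep}

\paragraph{The laminate.} Write $\mu=F\star_{g+a^2d\varphi^2}$, and put $b=a|d\varphi|_g$ and $\sigma=\sqrt{1+b^2}$. In the chart, split $1$-forms $g$-orthogonally as $\beta=\beta^T+\beta^N$, with $\beta^N$ parallel to $d\varphi$. Then
\begin{equation}\label{eq:effective}
\mu\beta=F\star_g\big(\sigma\beta^T+\sigma^{-1}\beta^N\big).
\end{equation}
Define the smooth functions
$$q=\frac{b\sqrt{2+b^2}}{1+b^2},\qquad w(x,\vartheta)=\sigma\,(1+q\cos\vartheta).$$
Since $1-q^2=\sigma^{-4}$, the function $w$ is positive, and its averages over $\vartheta$ satisfy
\begin{equation}\label{eq:averages}
\langle w\rangle=\langle w^{-1}\rangle=\sigma .
\end{equation}
Set $w_\varepsilon(x)=w(x,\varphi(x)/\varepsilon)$ and $\mu_\varepsilon=Fw_\varepsilon\star_g$. These Hodge operators are conformal to $g$, uniformly comparable to $\mu$, and equal to $\mu$ outside $\supp a$.

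\paragraph{Compactness of eigenforms.} Suppose that $d\beta_\varepsilon=\lambda_\varepsilon\mu_\varepsilon\beta_\varepsilon$ along a sequence $\varepsilon\to0$, with $\lambda_\varepsilon\to\lambda\neq0$ and $\beta_\varepsilon$ bounded in $L^2$. Away from $\supp a$, elliptic regularity gives a subsequence which converges in $C^\infty_{loc}$. In the chart we use that all $y$-derivatives of $\mu_\varepsilon$ are bounded uniformly in $\varepsilon$, as in the regularity theory of laminates \cite{CKV}.

Drop the index $\varepsilon$ from $\beta_\varepsilon$, and identify $\beta$ and $u=\mu_\varepsilon\beta$ with vector fields, the third coordinate being $\varphi$. Then $\curl\beta=\lambda_\varepsilon u$ and $\dv u=0$. For $\gamma$ supported in a fixed compact subset of the chart,
\begin{equation}\label{eq:divcurl}
\norm\gamma_{L^2}\le C\big(\norm{\curl\gamma}_{H^{-1}}+\norm{\dv(\mu_\varepsilon\gamma)}_{H^{-1}}+\norm\gamma_{H^{-1}}\big).
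\end{equation}
To see this, view $\gamma$ on a flat torus and write $\gamma=\nabla p+\gamma'$ with $\dv\gamma'=0$ and $\int p=0$. The norm $\norm{\gamma'}_{L^2}$ is bounded by the first and third terms on the right, and $\norm p_{H^1}\le C\norm\gamma_{L^2}$. Now use $\int\gamma\cdot\mu_\varepsilon\gamma=\int\gamma'\cdot\mu_\varepsilon\gamma-\int p\dv(\mu_\varepsilon\gamma)$.

Assume that $\partial_y^I\beta$ is bounded in $L^2_{loc}$ for $|I|\le k$. Take $\gamma=\partial_{y_i}(\chi\,\partial_y^I\beta)$ with $|I|=k$ and $\chi$ a cutoff function. Then
$$\curl\gamma=\partial_{y_i}\big(\nabla\chi\times\partial_y^I\beta+\lambda_\varepsilon\chi\,\partial_y^Iu\big)$$
is bounded in $H^{-1}$. The field $\mu_\varepsilon\gamma$ differs by an $L^2$-bounded term from $\partial_{y_i}(\chi\,\partial_y^Iu)$, whose divergence $\partial_{y_i}(\nabla\chi\cdot\partial_y^Iu)$ is bounded in $H^{-1}$. By \eqref{eq:divcurl} and induction, all $y$-derivatives of $\beta$ and $u$ are bounded in $L^2_{loc}$. The equations
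$$\partial_\varphi\beta_1=\partial_1\beta_3+\lambda_\varepsilon u_2,\qquad \partial_\varphi\beta_2=\partial_2\beta_3-\lambda_\varepsilon u_1,\qquad \partial_\varphi u_3=-\partial_1u_1-\partial_2u_2$$
then bound $\beta_1,\beta_2,u_3$ locally in $H^1_\varphi H^k_y$ for every $k$. So a subsequence of these three functions converges locally uniformly, together with all $y$-derivatives.

The pair $(\beta_1,\beta_2)$ determines $\beta^T$, and $u_3$ determines $w_\varepsilon\beta^N$, through smooth linear maps which do not depend on $\varepsilon$. Hence there is a $1$-form $\beta_0$ such that
\begin{equation}\label{eq:corrector}
\beta_\varepsilon=\beta_0^T+\frac{\beta_0^N}{\sigma w_\varepsilon}+o(1),\qquad
\mu_\varepsilon\beta_\varepsilon=F\star_g\Big(w_\varepsilon\beta_0^T+\frac{\beta_0^N}{\sigma}\Big)+o(1).
\end{equation}
The errors tend to zero locally uniformly with all their $y$-derivatives. By \eqref{eq:effective} and \eqref{eq:averages},
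\begin{equation}\label{eq:weak}
\beta_\varepsilon\rightharpoonup\beta_0,\qquad \mu_\varepsilon\beta_\varepsilon\rightharpoonup\mu\beta_0,\qquad \beta_\varepsilon\wedge\mu_\varepsilon\beta'_\varepsilon\rightharpoonup\beta_0\wedge\mu\beta_0',
\end{equation}
where $\beta'_\varepsilon$ is any other sequence of the same kind. Thus $d\beta_0=\lambda\mu\beta_0$, the form $\beta_0$ is smooth, and orthonormal families of eigenforms have orthonormal limits.

\paragraph{Convergence of the spectrum.} The eigenvalues $\lambda_k(\mu_\varepsilon)$ are bounded and bounded away from zero by \eqref{eq:minmax}. The previous paragraph therefore gives $\lambda_k(\mu)\le\liminf\lambda_k(\mu_\varepsilon)$.

For the opposite inequality, let $\omega$ be a smooth exact $2$-form. In the chart write $\omega=\omega^N+d\varphi\wedge\tau$, with $\omega^N$ parallel to $\star_gd\varphi$ and $\tau=\tau^T$. Put
$$\omega_\varepsilon=\omega+d\big(\varepsilon q\sin(\varphi/\varepsilon)\,\tau\big)=\omega^N+\frac{w_\varepsilon}\sigma\,d\varphi\wedge\tau+O(\varepsilon).$$
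Then $\omega_\varepsilon$ is exact, depends linearly on $\omega$, and converges weakly to $\omega$. By \eqref{eq:averages}, its energy density converges weakly to $F^{-1}(\sigma|\omega^N|_g^2+\sigma^{-1}|d\varphi\wedge\tau|_g^2)$. So $\cE_{\mu_\varepsilon}(\omega_\varepsilon)\to\cE_\mu(\omega)$, and \eqref{eq:minmax} gives $\limsup\lambda_k(\mu_\varepsilon)\le\lambda_k(\mu)$.

In particular, for small $\varepsilon$ the operator $\mu_\varepsilon$ has a simple eigenvalue $\lambda_\varepsilon\to1$. With a suitable normalization and sign, its eigenforms $\alpha_\varepsilon$ satisfy \eqref{eq:corrector} with $\beta_0=\alpha$, and converge to $\alpha$ in $C^\infty_{loc}$ away from $\supp a$. They have no zeros near $Q$ and vanish transversely elsewhere. Since $(\sigma w)^{-1}=1+O(b)$, they satisfy \eqref{eq:angle}. The required simple pairs are $(\alpha_\varepsilon,\lambda_\varepsilon\mu_\varepsilon)$.

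\paragraph{The conjugacy.} Let $R_\varepsilon$ be the Reeb field of $\alpha_\varepsilon$ near $Q$, and let $u=\mu_\varepsilon\alpha_\varepsilon$. The function $u_3$ converges uniformly to a function without zeros on $Q$, because $d\varphi(R)>0$. We may therefore parametrize the orbits of $R_\varepsilon$ by $\varphi$. Their position $y$ and their Reeb time $t$ then satisfy
$$\frac{dy_1}{d\varphi}=\frac{u_1}{u_3},\qquad\frac{dy_2}{d\varphi}=\frac{u_2}{u_3},\qquad \frac{dt}{d\varphi}=\frac{\alpha_\varepsilon(u)}{u_3}.$$
By \eqref{eq:corrector}, the right-hand sides have the form $V(y,\varphi,\varphi/\varepsilon)+o(1)$, together with all $y$-derivatives, where $V$ is smooth and periodic in the last variable. The denominator does not oscillate. So, by the computation behind \eqref{eq:weak}, the average $\langle V\rangle$ is the right-hand side of the corresponding system for $\alpha$.

Gronwall's inequality bounds all derivatives of the solutions with respect to the initial point $p\in D$, and these derivatives are uniformly Lipschitz in $\varphi$. Any subsequential limit solves the averaged integral equation. Hence the solutions converge to those for $\alpha$, uniformly in $\varphi$ and with all $p$-derivatives. At points outside $\supp a$ the right-hand sides converge in $C^\infty$, so there the $\varphi$-derivatives of the solutions converge as well.

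Define $\Psi_\varepsilon$ on $Q$ by sending the time-$t$ image of $p\in D$ under $R$ to its time-$t$ image under $R_\varepsilon$. We have just shown that $\Psi_\varepsilon\to\id$ uniformly on $Q$, and in $C^\infty$ near $\partial Q$. In the coordinates $(p,t)$,
$$\Psi_\varepsilon^*\alpha_\varepsilon=dt+\alpha_\varepsilon|_D,\qquad \alpha=dt+\alpha|_D .$$
Since $D$ is disjoint from $\supp a$, it follows that $\Psi_\varepsilon^*\alpha_\varepsilon\to\alpha$ in $C^\infty$ on all of $Q$.

Finally, interpolate between $\Psi_\varepsilon$ and the identity in a fixed collar of $\partial Q$, and extend by the identity. The result is a local diffeomorphism of $M$ of degree one, hence a diffeomorphism, and it satisfies \eqref{eq:approx}. It is supported in a ball, so it is isotopic to the identity by Cerf's theorem \cite{Cerf}. \qed

\section{Free metrics and local correction}\label{sec:free}

We now fix the contact form and move the metric by diffeomorphisms. We work in a Darboux chart $(t,y_1,y_2)$ with
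$$\alpha=dt+\eta,\qquad \eta=\eta_1\,dy_1+\eta_2\,dy_2=\tfrac\kappa2\,(y_1\,dy_2-y_2\,dy_1).$$
The constant $\kappa>0$ will be fixed in Lemma \ref{lem:model}. The Reeb field is $R=\partial_t$, and $\ker\alpha$ is spanned by $e_i=\partial_i-\eta_i\partial_t$ for $i=1,2$. Repeated indices are summed. The \emph{defect} of a metric $h$ is
$$\cD(h)=\big(h(R,e_1),\,h(R,e_2)\big).$$
It vanishes exactly where $\alpha$ is a rotational Beltrami form for $h$.

\subsection{The linearized equation}

For a vector field $W$, put $\cL_hW=\cD(L_Wh)$. Set $v=h(W,R)$ and $p_i=h(W,e_i)$, and write $\nabla_Re_i+\nabla_{e_i}R=A_i^je_j+b_iR$ for the Levi-Civita connection of $h$. Then
$$(\cL_hW)_i=\partial_tp_i+e_iv-A_i^jp_j-b_iv .$$
The formal adjoint with respect to Lebesgue measure acts on $Y=(Y^1,Y^2)$ by $\cL_h^*Y=-(TY,SY)$, where
$$(TY)^j=\partial_tY^j+A_i^jY^i,\qquad SY=e_iY^i+b_iY^i .$$
The operator $T$ can be used to eliminate $t$-derivatives of $Y$. Doing so, we find
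\begin{equation}\label{eq:Sk}
\partial_t^k\,SY=S_kY+(\text{a differential operator applied to }TY).
\end{equation}
Here $S_kY$ is a linear form in the six quantities $(Y,\partial_1Y,\partial_2Y)$, whose coefficients are smooth functions of the point and of a finite jet of $h$.

\begin{defi}
The metric $h$ is \emph{free} at a point of the chart if $S_0,\dots,S_5$ are linearly independent there.
\end{defi}

Freeness is an open condition on a finite jet of $h$. If $h$ is free, then $Y$ is a linear combination of $S_0Y,\dots,S_5Y$. By \eqref{eq:Sk}, there is then a differential operator $\mathcal M_h$ with $\mathcal M_h\cL_h^*=\id$. Taking adjoints,
\begin{equation}\label{eq:rightinverse}
\cL_h\,\mathcal M_h^*=\id .
\end{equation}
The coefficients of $\mathcal M_h^*$ are again smooth functions of the point and of a finite jet of $h$.

\begin{lemma}\label{lem:NM}
Let $h_0$ be free on a closed ball $B$ in the chart. Suppose that $h_n\to h_0$ in $C^\infty(B)$, and let $r_n\to0$ in $C^\infty$ be $\R^2$-valued functions supported in $B$. For large $n$ there are diffeomorphisms $\Xi_n$ supported in $B$ such that $\Xi_n\to\id$ in $C^\infty$ and
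$$\cD(\Xi_n^*h_n)=\cD(h_n)+r_n .$$
\end{lemma}
\begin{proof}
We use the Nash--Moser theorem in the following form \cite[Theorem III.1.1.3]{Hamilton}. If a smooth tame map between tame Fr\'echet spaces has a derivative with a smooth tame family of right inverses, then the map has a smooth local right inverse through each point.

The space $C^\infty(B)$ and its subspace $C_0^\infty(B)$ of functions vanishing to infinite order on $\partial B$ are tame \cite[Section II.1.3]{Hamilton}. For $h$ near $h_0$ and small $V\in C_0^\infty(B;\R^3)$, put $\Xi=\id+V$ and
$$P(h,V)=\big(h,\ \cD(\Xi^*h)-\cD(h)\big).$$
This map is smooth and tame, and its second component lies in $C_0^\infty(B;\R^2)$. Its derivative is triangular, with diagonal entries the identity and $\dot V\mapsto\cL_{\Xi^*h}(d\Xi^{-1}\dot V)$. Near $(h_0,0)$ the metric $\Xi^*h$ is free, so \eqref{eq:rightinverse} provides right inverses. They are differential operators, so they preserve $C_0^\infty(B)$ and form a smooth tame family. We apply the local right inverse of $P$ through $(h_0,0)$ to $(h_n,r_n)$.
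\end{proof}

\subsection{A free local model}

\begin{lemma}\label{lem:model}
For some $\kappa>0$ there are a closed ball $B$ around the origin and an orientation-preserving embedding $\iota:B\to\R^3$ such that the pullback $h$ of the Euclidean metric is free and satisfies $\cD(h)=0$.
\end{lemma}
\begin{proof}
We construct $\iota$ as an evolving surface with speed
$$s(t,y)=1+\tfrac12y_1^2+t\,y_1y_2+t^4y_1+t^5y_2 .$$
Let $n$ be the unit normal of the surface $\iota(t,\cdot)$, and let $\eta^\sharp$ be the tangent vector dual to $\eta$ for the induced metric. By the Cauchy--Kovalevskaya theorem, the problem
$$\partial_t\iota=s^2\eta^\sharp+s\sqrt{1-s^2|\eta^\sharp|^2}\;n,\qquad \iota(0,y)=(y_1,y_2,0),$$
has a solution near the origin which is analytic in $(t,y,\kappa)$ for small $\kappa$. Taking $n=(0,0,1)$ at $t=0$, it is an orientation-preserving embedding near the origin. It satisfies $|\partial_t\iota|=s$ and $\partial_t\iota\cdot\partial_i\iota=s^2\eta_i$. Hence $\cD(h)=0$ and $h(R,R)=s^2$. It remains to check freeness at the origin for small $\kappa>0$.

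Put $\gamma_{ij}=h(e_i,e_j)$ and $H=s^2\gamma^{-1}$. For $W=zR+V^je_j$, the identity $\cD(h)=0$ gives
$$(\cL_hW)_i=\gamma_{ij}\,\partial_tV^j+s^2\big(e_iz+V^j\,d\eta(\partial_j,\partial_i)\big).$$
In terms of $Z=\gamma Y$, the equation $TY=0$ and the operator $S$ therefore become, up to invertible factors,
$$\partial_tZ=\kappa JHZ,\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\text{and}\qquad e_i(HZ)^i .$$
The solution of the first equation is $Z=\Pi(t,y)Z_0(y)$, where $\Pi=I+\kappa J\int_0^tH\,dt+O(\kappa^2)$. Put $N=H\Pi$. On the axis $y=0$ we have $e_i=\partial_i$, so there
$$e_i(HZ)^i=N^{ij}\,\partial_iZ_{0,j}+(\partial_iN^{ij})\,Z_{0,j}.$$
By \eqref{eq:Sk}, freeness at the origin means that the six coefficients in this expression have linearly independent $5$-jets at $t=0$. Equivalently, this must hold for the restrictions to the axis of
\begin{equation}\label{eq:six}
N^{22},\quad \frac{N^{12}-N^{21}}\kappa,\quad N^{11}-N^{22},\quad N^{12}+N^{21},\quad \partial_iN^{i1},\quad\partial_iN^{i2}.
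\end{equation}
Since $H$ is symmetric, these functions extend analytically to $\kappa=0$. It suffices to prove independence there.

For $\kappa=0$ we have $N=H$ and $\partial_t\iota=sn$, and $\gamma$ is the induced metric. Together with the second fundamental form $\mathrm{II}$, it evolves by
$$\partial_t\gamma=-2s\,\mathrm{II},\qquad \partial_t\mathrm{II}=\nabla^2s-s\,\mathrm{II}\,\gamma^{-1}\mathrm{II},\qquad \gamma|_{t=0}=I,\quad \mathrm{II}|_{t=0}=0 .$$
On the axis $s=1$, and we obtain
$$\mathrm{II}=\begin{pmatrix}t&t^2/2\\t^2/2&0\end{pmatrix}+O(t^3),\qquad H=\begin{pmatrix}1+t^2&t^3/3\\t^3/3&1\end{pmatrix}+O(t^4).$$
To find the $y$-derivatives of $\gamma$, compare with the solution in which $t^4y_1+t^5y_2$ is deleted from $s$. That solution is symmetric under $y\mapsto-y$, so its metric has vanishing first $y$-derivatives on the axis. The deletion changes $\iota$ and $\mathrm{II}$ by $O(t^5)$. Since $\mathrm{II}=O(t)$, it changes $\gamma$ by $O(t^6)$. Thus on the axis $\partial_iH^{ij}=2(\partial_is)\gamma^{ij}+O(t^6)$.

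The functions \eqref{eq:six} at $\kappa=0$ therefore have leading terms
$$1,\qquad 2t,\qquad t^2,\qquad \tfrac23t^3,\qquad 2t^4,\qquad 2t^5,$$
the second one coming from $HJ\int_0^tH\,dt=tJ+O(t^2)$. Their $5$-jets are independent.
\end{proof}

\begin{corollary}\label{cor:local}
Let $g$ be a metric on $M$. Every point at which $\alpha$ is a contact form has a neighborhood $V$, contained in a Darboux chart, with the following property. For every nonempty open set $V'\subset M$ there is an orientation-preserving embedding $j:V\to V'$ such that $j^*g$ is free and $\cD(j^*g)=0$.
\end{corollary}
\begin{proof}
Shrink the ball $B$ of Lemma \ref{lem:model} so that it lies in a Darboux chart around the point. Let $V$ be a smaller open ball, and let $\chi$ be supported in $B$ and equal to $1$ on $V$. Fix $x\in V'$ and an oriented orthonormal basis of $T_xM$, and put $j_r=\exp_x(r\iota)$. As $r\to0$, the metrics $h_r=r^{-2}j_r^*g$ converge in $C^\infty(B)$ to the metric of Lemma \ref{lem:model}. Lemma \ref{lem:NM}, applied with the correction $-\chi\cD(h_r)$, gives diffeomorphisms $\Xi_r$. For small $r$ the map $j=j_r\circ\Xi_r|_V$ has the required properties, as neither of them is affected by a constant rescaling of the metric.
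\end{proof}

\section{Exact realization}\label{sec:proof}

In this section we combine the two previous ones. Theorems \ref{thm:main} and \ref{thm:near} will both follow from the next statement.

\begin{theorem}\label{thm:relative}
Let $\alpha$ vanish transversely, with zero set $Z$, and let $O$ be a neighborhood of $Z$. Suppose that $d\alpha=\mu_0\alpha$, where $\mu_0$ is conformal to $g$ near $Z$. Then there are
\begin{enumerate}
\item a form $\tilde\alpha$, arbitrarily $C^\infty$-close to $\alpha$ and equal to $\alpha$ outside $O$,
\item a diffeomorphism $\Phi$, isotopic and arbitrarily $C^0$-close to the identity,
\item a Hodge operator $\tilde\mu$ conformal to $\Phi^*g$,
\end{enumerate}
such that $d\tilde\alpha=\tilde\mu\tilde\alpha$. Any finite number of the eigenvalues $\lambda_k(\tilde\mu)$ can be made arbitrarily close to $\lambda_k(\mu_0)$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:relative}}

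\paragraph{Preparing the balls.} Let $X$ be the vector field dual to $\alpha$ for the metric of $\mu_0$. It is a positive multiple of the Reeb field on $M\setminus Z$. Its zeros are hyperbolic, since $\nabla X$ is symmetric and invertible there. So some open neighborhood $O_1$ of $Z$ contains no complete nonconstant orbit. We shrink $O$ so that it is open and $\overline O\subset O_1$.

We claim that there are finitely many pairwise disjoint closed disks $D_i\subset M\setminus\overline O$, transverse to $X$ and of arbitrarily small diameter, whose union meets every nonconstant orbit; compare \cite{Wilson}. Indeed, cover $M\setminus O_1$ by finitely many flow boxes in $M\setminus\overline O$, and treat them in turn. Each orbit segment of a box meets the previously chosen disks in finitely many points. We can therefore cover the base of the box by finitely many small disks, and place these at distinct heights which avoid the previous ones.

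If the diameters are small, each $D_i$ lies in one of the neighborhoods of Corollary \ref{cor:local}. Choose disjoint open balls $V_i'\supset D_i$ of small diameter in $M\setminus\overline O$. The corollary embeds a closed ball around $D_i$, which we take inside $V_i'$, into $V_i'$. By the disk theorem, this embedding extends to a diffeomorphism supported in $V_i'$ and isotopic to the identity. We replace $g$ by its pullback under these diffeomorphisms. Then $g$ is free near $D=\bigcup D_i$, and there $d\alpha=f\star_g\alpha$ with $f>0$.

Put $\mu=\chi f\star_g+(1-\chi)\mu_0$, where $\chi$ is a cutoff function equal to $1$ near $D$. Then $d\alpha=\mu\alpha$. If the support of $\chi$ is close enough to $D$, the eigenvalues under consideration change arbitrarily little, by Lemma \ref{lem:ae}. Choose disjoint closed balls $B_i\subset M\setminus\overline O$ with $D_i\subset\Int B_i$, near which $\chi=1$ and $g$ is free, and put $U=\bigcup\Int B_i$. Let $A\ne M$ be a compact neighborhood of $Z\cup\overline U$ near which $\mu$ is conformal to $g$. By Lemma \ref{lem:simple}, applied in a ball disjoint from $A$, we may assume that $(\alpha,\mu)$ is a simple pair.

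\paragraph{Corrugating.} Apply Proposition \ref{prop:approx}. The forms $\hat\alpha_n=\Psi_n^*\alpha_n$ converge to $\alpha$ in $C^\infty$. They are rotational Beltrami forms for the metrics $\Psi_n^*g$, which equal $g$ on $\Int A$.

\paragraph{Pushing the error into the balls.} We construct diffeomorphisms $\Theta_n\to\id$ in $C^\infty$ such that
\begin{equation}\label{eq:push}
\Theta_n^*\hat\alpha_n=\alpha\quad\text{outside a compact subset of }U\cup O .
\end{equation}
Put $\rho=\hat\alpha_n-\alpha$ and $\alpha^\tau=\alpha+\tau\rho$ for $\tau\in[0,1]$. On any fixed compact subset of $M\setminus Z$ these are contact forms for large $n$, with Reeb fields $R^\tau$. Let $\psi$ vanish near $Z$ and equal $1$ near $M\setminus O$.

There are functions $K^\tau$, supported in a fixed compact subset of $M\setminus Z$ and tending to zero in $C^\infty$ as $n\to\infty$, such that
$$R^\tau K^\tau=-\psi\rho(R^\tau)\quad\text{outside a fixed compact subset of }U .$$
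To see this, use a fixed partition of unity to reduce to a right-hand side supported near one point $x\in\supp\psi$. If $x\in U$, take $K^\tau=0$. Otherwise, an embedded orbit segment joins $x$ to a point of $U$. In a flow box of $R^\tau$ around this segment, integrate the right-hand side along the orbits in the direction of $U$, and cut off the result inside $U$.

Define $W^\tau=K^\tau R^\tau+Y^\tau$, where $Y^\tau\in\ker\alpha^\tau$ is determined by $\iota_{Y^\tau}d\alpha^\tau=-\psi\rho-dK^\tau$ on $\ker\alpha^\tau$. Then
$$L_{W^\tau}\alpha^\tau+\psi\rho=\big(R^\tau K^\tau+\psi\rho(R^\tau)\big)\alpha^\tau .$$
So $L_{W^\tau}\alpha^\tau+\rho$ vanishes outside a fixed compact subset of $U\cup O$. Since $W^\tau\to0$ in $C^\infty$, the time-one maps $\Theta_n$ satisfy \eqref{eq:push} for large $n$.

\paragraph{Removing the error.} Let $\tilde\alpha$ equal $\Theta_n^*\hat\alpha_n$ on $O$ and $\alpha$ elsewhere, and put $h_n=(\Psi_n\circ\Theta_n)^*g$. By \eqref{eq:push}, $\tilde\alpha$ is smooth and agrees with $\Theta_n^*\hat\alpha_n$ outside a compact subset of $U$. There it is a rotational Beltrami form for $h_n$.

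On $B_i$ we have $\tilde\alpha=\alpha$, and $h_n=\Theta_n^*g\to g$ in $C^\infty$. The defect $\cD(h_n)$ is thus supported in $\Int B_i$ and tends to zero in $C^\infty$. Lemma \ref{lem:NM} with $r_n=-\cD(h_n)$ gives diffeomorphisms $\Xi_n$, supported in $\overline U$, such that $\tilde\alpha$ is a rotational Beltrami form for $\Xi_n^*h_n$ on all of $M$. We take $\Phi=\Psi_n\circ\Theta_n\circ\Xi_n$ with $n$ large.

The resulting Hodge operator $\tilde\mu$ equals $(\Psi_n\circ\Theta_n)^*\mu_n$ outside $U$, and on $\overline U$ both converge uniformly to $\mu$. By \eqref{eq:minmax} and \eqref{eq:approx}, $\lambda_k(\tilde\mu)\to\lambda_k(\mu)$ for every $k$. \qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:near}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\mu_0$ with $d\alpha=\mu_0\alpha$, taking $\mu_0=\star_{g_0}$ if $g_0$ is given. Apply Theorem \ref{thm:relative} with $Z=O=\emptyset$. Then $(\Phi^{-1})^*\alpha$ is a rotational Beltrami form for $g$. The statement about eigenvalues follows since the spectrum is invariant under pullback.
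\end{proof}

For Theorem \ref{thm:near} we use two results of \cite{CK}. The \emph{signature} of a zero is that of the symmetric form $\nabla\alpha$ at that point; it equals $\pm1$.
\begin{enumerate}
\item[(a)] Let $\beta$ be a germ of near-contact form which vanishes at a zero $p$ of a near-contact form $\alpha$, with the same signature. Then there is a homeomorphism, supported in a given neighborhood of $p$, fixing $p$ and smooth elsewhere, which pulls $\alpha$ back to a positive multiple of $\beta$ near $p$. This is \cite[Lemma 4.16]{CK}, whose proof is local.
\item[(b)] If $\alpha'$ is sufficiently $C^2$-close to a near-contact form $\alpha$, and $\alpha'$ and $d\alpha'$ have the same zeros, then $\alpha'$ is near-contact and its kernel is equivalent to $\ker\alpha$ \cite[Propositions 3.8 and 3.9]{CK}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:near}]
We first show that, arbitrarily close to any point $x\in M$, there is a local curl eigenform of $g$ with positive eigenvalue and a transverse zero. On the flat torus $\R^3/2\pi\mathbb Z^3$, the form
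$$(\sin x_3+\cos x_2)\,dx_1+(\sin x_1+\cos x_3)\,dx_2+(\sin x_2+\cos x_1)\,dx_3$$
has eigenvalue $1$ and a transverse zero at $x_1=x_2=x_3=3\pi/4$. By Lemma \ref{lem:simple} we make this eigenvalue simple without changing the metric near that zero. On a fixed ball around the zero, we then use a cutoff function to replace the flat metric by $r^{-2}\exp_x(r\,\cdot)^*g$. For small $r$ this is a $C^\infty$-small perturbation, so the simple eigenform and its transverse zero persist. Transporting it to $M$ gives a local eigenform $\beta$ as claimed. The forms $\pm\beta$ have opposite signatures.

After a small isotopy supported in $O$, each zero of $\alpha$ is the zero of such a form $\beta$ with the same signature. Apply (a), and divide by a positive function on the complement of the zeros which equals $1$ outside $O$. This gives a smooth near-contact form $\alpha_1$ which equals $\alpha$ outside $O$, equals $\beta$ near each zero, and has kernel equivalent to $\ker\alpha$. By patching, $d\alpha_1=\mu_0\alpha_1$ for a Hodge operator $\mu_0$ which is conformal to $g$ near the zeros. We apply Theorem \ref{thm:relative} to $\alpha_1$, replace $\Phi$ by its inverse, and conclude with (b).
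\end{proof}

\section{Application: Every contact structure is a first curl eigenform}\label{sec:first}

By Theorem \ref{thm:main}, it is enough to prove Theorem \ref{thm:first} in one conformal class of our choosing. We first select a contact form for which the helicity is small on all other invariant densities.

\begin{lemma}\label{lem:openbook}
For every contact structure $\xi$ and every $\Lambda>1$, there is a contact form $\alpha$ with kernel isotopic to $\xi$ and the following property. If $u\in L^2(M)$, the form $u\,d\alpha$ is exact and $\int_Mu\,\alpha\wedge d\alpha=0$, then
$$|\cH(u\,d\alpha)|\le\frac1{2\Lambda}\int_Mu^2\,\alpha\wedge d\alpha .$$
\end{lemma}
\begin{proof}
By Giroux's theorem \cite{Giroux}, $\xi$ is supported by an open book with connected binding, and any two contact structures supported by it are isotopic. Write $M=Y\cup N$, where $\theta:Y\to\R/\mathbb Z$ is the mapping torus and $N$ is a solid torus around the binding, with angle $\phi\in\R/\mathbb Z$ along the binding.

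As in \cite{TW}, there is a $1$-form $\eta$ on $Y$ with $d\theta\wedge d\eta>0$ which equals $x\,d\phi$ near the boundary, where $x\le1$ is a collar coordinate. Fix an irrational $c>0$. Adding a multiple of $d\theta$ by a function, we may assume instead that $\eta=x(d\phi-c\,d\theta)$ near $\partial Y$. For small $\varepsilon>0$, define
$$\alpha=d\theta+\varepsilon\eta\ \text{ on }Y,\qquad \alpha=d\theta+z(d\phi-c\,d\theta)\ \text{ on }N .$$
Here $z\in[\varepsilon,1/c]$ extends the coordinate $\varepsilon x$, and $1-cz$ is the squared radial coordinate around the binding. This is a contact form supported by the open book. On $N$ its Reeb field is $\partial_\theta+c\,\partial_\phi$.

Let $u$ be as in the statement. Since $u\,d\alpha$ is closed, $u$ is invariant under the Reeb flow. As $c$ is irrational, $u=u(z)$ on $N$. Put $G(z)=\int_\varepsilon^zu$ and $m=G(1/c)=\int_Nu\,\alpha\wedge d\alpha$. Split $u\,d\alpha=\omega_N+\omega_Y$ into its restrictions to $N$ and $Y$. The form $\omega_N$ has the bounded primitive
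$$\beta=cm\,d\theta+G(z)(d\phi-c\,d\theta)\ \text{ on }N,\qquad \beta=cm\,d\theta\ \text{ on }Y .$$
So $\omega_Y=\varepsilon u\,d\eta$ is exact as well, and
$$\cH(u\,d\alpha)=cm^2+2cm\int_Yd\theta\wedge\omega_Y+\cH(\omega_Y).$$
Let $\norm u_Y$ be the $L^2$ norm for the fixed volume form $d\theta\wedge d\eta$. Since $u$ has mean zero, $|m|=|\int_Yu\,\alpha\wedge d\alpha|\le C\varepsilon\norm u_Y$. The form $\omega_Y$ is supported in the fixed domain $Y$ and has $L^2$ norm at most $C\varepsilon\norm u_Y$. Hence
$$|\cH(u\,d\alpha)|\le C\varepsilon^2\norm u_Y^2\le C'\varepsilon\int_Mu^2\,\alpha\wedge d\alpha,$$
with constants independent of $\varepsilon$. We take $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
Let $\alpha$ be as in Lemma \ref{lem:openbook}, with Reeb field $R$, and choose $\mu$ with $d\alpha=\mu\alpha$. Every $1$-form splits $\mu$-orthogonally as $u\alpha+\gamma$ with $\gamma(R)=0$. For $\delta>0$, define the Hodge operator
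$$\mu_\delta(u\alpha+\gamma)=u\,d\alpha+\delta\,\mu\gamma .$$
It has $\alpha$ as an eigenform with eigenvalue $1$. We claim that for some $\delta$, no eigenform orthogonal to $\alpha$ has a nonzero eigenvalue in $[-\Lambda,\Lambda]$.

Otherwise, there are such eigenforms $\beta_\delta=u_\delta\alpha+\gamma_\delta$ along a sequence $\delta\to0$, with eigenvalues $\lambda_\delta$. We normalize them, so that
$$\int_Mu_\delta^2\,\alpha\wedge d\alpha+\delta\int_M\gamma_\delta\wedge\mu\gamma_\delta=1,\qquad \int_Mu_\delta\,\alpha\wedge d\alpha=0 .$$
The forms $\omega_\delta=\mu_\delta\beta_\delta$ are exact and satisfy $|\cH(\omega_\delta)|=1/|\lambda_\delta|\ge1/\Lambda$. Since $\delta\gamma_\delta\to0$ in $L^2$, a subsequence converges weakly to an exact form $u\,d\alpha$, where $u$ has mean zero and $\int u^2\,\alpha\wedge d\alpha\le1$. By weak continuity, $|\cH(u\,d\alpha)|\ge1/\Lambda$. This contradicts Lemma \ref{lem:openbook}.

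Let $g_0$ be the metric of such an operator $\mu_\delta$. Then $\lambda_1=1$, $\lambda_2>\Lambda$ and $\lambda_{-1}<-\Lambda$. Theorem \ref{thm:main} gives a metric $f^2g$ for which the two strict inequalities persist and $\Phi^*\alpha$ is an eigenform with eigenvalue $1$. This eigenvalue must be $\lambda_1$, so it is simple, and $\ker\Phi^*\alpha$ is isotopic to $\xi$.
\end{proof}

\end{document}
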